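# The Ogus and de Rham–Betti conjectures for products of abelian varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** The de Rham cohomology of an abelian variety over $\bar{\mathbb Q}$ comes with crystalline Frobenius operators and with periods. The Ogus conjecture predicts that the former suffice to single out the Hodge classes. The de Rham–Betti conjecture, a weak form of Grothendieck's period conjecture, predicts the same of the latter.

We prove that if the Ogus conjecture holds for two abelian varieties, then it holds for their product. We prove the same for the de Rham–Betti conjecture when one of the two has no factor of type IV. The method also gives the de Rham–Betti conjecture for arbitrary products of Jacobians of modular curves, Jacobians of Fermat curves, and abelian varieties with real multiplication.

## 1. Introduction

**1.1.** Let $A$ be an abelian variety over $\bar{\mathbb Q}\subset\mathbb C$. Write $G_B(A)\subset \mathrm{GL}(H^1_B(A))$ for its Mumford–Tate group, and $G_{dR}(A)\subset\mathrm{GL}(H^1_{dR}(A))$ for the de Rham form of this group.

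The crystalline Frobenius operators at almost all places define a Tannakian group $G_{Og}(A)\subset G_{dR}(A)$. The comparison between de Rham and singular cohomology defines a Tannakian group $G_{dRB}(A)\subset G_B(A)$. Both are recalled in §3. The *Ogus conjecture* and the *de Rham–Betti conjecture* for $A$ are the equalities
$$\mathrm{Og}(A):\ G_{Og}(A)=G_{dR}(A),\qquad\qquad \mathrm{dRB}(A):\ G_{dRB}(A)=G_B(A).$$

Both can be restated in terms of classes $x\in H^{2n}_{dR}(A^k)$, see [An04, §§7.4–7.5]. The first says that $x$ is a Hodge class if $\varphi_v(x)=p^nx$ at almost all places $v$, with $p$ the residue characteristic. The second says that $x$ is a Hodge class if its periods lie in $(2\pi i)^n\mathbb Q$. Whether these Hodge classes are algebraic is a separate question, which we do not address.

**1.2. Main theorem.** *Let $A_1$ and $A_2$ be abelian varieties over $\bar{\mathbb Q}$.*

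1. *If $\mathrm{Og}(A_1)$ and $\mathrm{Og}(A_2)$ hold, then so does $\mathrm{Og}(A_1\times A_2)$.*
2. *If $\mathrm{dRB}(A_1)$ and $\mathrm{dRB}(A_2)$ hold, and $A_1$ has no simple factor of type IV, then $\mathrm{dRB}(A_1\times A_2)$ holds.*

Theorems 7.1 and 7.2 are versions for abelian motives, the second under a weaker hypothesis. Theorem 7.3 gives unconditional cases of the de Rham–Betti conjecture.

**1.3. Remark.**

1. The hypotheses say only that the group attached to $A_1\times A_2$ surjects onto the group of each factor. It could still be the graph of an isomorphism that is not explained by Hodge classes. The content of the theorem is that such graphs do not occur.
2. For the Ogus conjecture the product problem is solved in full. For the de Rham–Betti conjecture it is not: if both varieties have factors of type IV, we need the conditions of Theorem 7.2.

**1.4. Remark.** Ogus proved his conjecture for abelian varieties of CM type [Og]. Bost's theorem [Bo] settles it for endomorphisms, and Tang [Ta] proved a variant for several further families. The de Rham–Betti conjecture for endomorphisms follows from Wüstholz's theorem [Wü], see [An04, BC]. Kreutz, Shen and Vial [KSV] proved it for products of elliptic curves. They also used the Kuga–Satake construction to treat isometries between the second cohomology groups of hyper-Kähler varieties. Kahn [Ka] treats both conjectures for products of elliptic curves, and Ji [Ji] treats the second for simple CM fourfolds. We know of no earlier general product theorem for either conjecture.

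The product theorem for the Mumford–Tate conjecture is due to Commelin [Co], after work of Vasiu [Va]. From these papers we take the reduction to adjoint motives and the use of Deligne's construction to return to abelian varieties.

**1.5. Strategy of the proof.**

1. A subgroup of a connected reductive group is the whole group once it surjects onto the abelianisation and onto the adjoint group.
2. The abelianisation is governed by CM motives (§4).
3. If surjectivity onto the adjoint group fails, then two simple factors are linked by a graph.
4. Deligne's construction lifts these factors to Mumford–Tate groups of new abelian varieties. We normalise it so that the determinant of the lift depends only on a marked Dynkin diagram (§5).
5. In the de Rham–Betti case the graph is defined over $\mathbb Q$, and this fixes the markings up to opposition. The lift then has an endomorphism that Wüstholz's theorem forbids.
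6. In the Ogus case the graph is only defined over $\bar{\mathbb Q}$. We recover the Galois action on the diagram from endomorphism algebras, and the marking from Mazur's theorem. The two lifts then have the same Frobenius up to roots of unity, so they are isogenous by Faltings's theorem.

**1.6. Notation.** We put $\Gamma_{\mathbb Q}=\mathrm{Gal}(\bar{\mathbb Q}/\mathbb Q)$. The Tannakian category generated by an object $M$ is $\langle M\rangle$. A Hodge cocharacter acts on $V^{p,q}$ with weight $p$.

## 2. Subgroups of reductive groups

*Readme. This section contains the two standard group-theoretic facts that we need. The second is a form of Goursat's lemma.*

**2.1. Lemma.** *Let $G$ be a connected reductive group in characteristic $0$. A closed subgroup $H$ that surjects onto $G^{ad}$ and onto $G^{ab}$ equals $G$.*

*Proof.* Over an algebraic closure we have $G=H\cdot Z(G)$. Taking commutators gives $G^{der}\subset H$. Now use surjectivity onto $G^{ab}$. ∎

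**2.2. Lemma.** *Let $G=\prod_{\tau\in I}G_\tau$ be a product of simple adjoint groups over $\bar{\mathbb Q}$. Let $H$ be a connected closed subgroup that surjects onto each $G_\tau$. Then $H=\prod_{\sigma\in J}H_\sigma$ is a product of simple adjoint groups. There is a surjection $\pi\colon I\to J$ such that $H\to G_\tau$ factors through an isomorphism $H_{\pi(\tau)}\to G_\tau$. We have $H=G$ if and only if $\pi$ is injective.*

*Proof.* The radical and the centre of $H$ have trivial image in every $G_\tau$, so $H$ is semisimple and adjoint. A surjection from $H$ onto a simple adjoint group kills all simple factors but one, and is an isomorphism on that one. This defines $\pi$, which is surjective because $H\to G$ is injective. For the last claim, compare dimensions. ∎

If $H\subset G$ is defined over $\mathbb Q$, these isomorphisms give a $\Gamma_{\mathbb Q}$-equivariant map from the Dynkin diagram of $G$ to that of $H$. We denote it by $\pi$ as well.

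## 3. Abelian motives and their realisations

*Readme. We set up the two realisations and list the known results that enter the proof.*

**3.1.** Let $\mathcal A$ be the Tannakian category of motives generated by abelian varieties over $\bar{\mathbb Q}$, in the sense of [An96]. It is semisimple. Its Hodge realisation is fully faithful, and the Tannakian group of $M\in\mathcal A$ is the Mumford–Tate group $G_B(M)$. See [DMOS, I] and [An96, 0.6.2]. The same holds over $\mathbb C$. We write $G_B(A)$ for $G_B(H^1(A))$, and similarly for the other groups.

Let $G_{dR}(M)$ be the automorphism group of the fibre functor $H_{dR}$ on $\langle M\rangle$. A *framing* of $M$ is a tensor isomorphism $H_B\otimes\bar{\mathbb Q}\to H_{dR}$ on $\langle M\rangle$. Framings exist. They identify $G_{dR}(M)$ with $G_B(M)_{\bar{\mathbb Q}}$, canonically up to inner automorphisms.

Let $G$ be a product of some of the $\mathbb Q$-simple factors of $G_B(M)^{ad}$. The representation $\mathrm{Lie}\,G$ defines a Lie algebra object $L\in\langle M\rangle$ with $G_B(L)=G$. We call $L$ an *adjoint motive*. It is simple exactly when $G$ is $\mathbb Q$-simple.

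**3.2.** A *de Rham–Betti structure* is a triple $(U,D,c)$, with $U$ a finite-dimensional $\mathbb Q$-vector space, $D$ a $\bar{\mathbb Q}$-vector space, and $c\colon D_{\mathbb C}\to U_{\mathbb C}$ an isomorphism. These triples form a neutral Tannakian category over $\mathbb Q$. The group of the triple attached to $M$ is $G_{dRB}(M)\subset G_B(M)$.

**3.3. Lemma** ([KSV]). *The group $G_{dRB}(M)$ is connected.*

*Proof.* Call this group $H$. Choose a tensor isomorphism $\eta\colon U\otimes\bar{\mathbb Q}\to D$ on the category generated by the triple. Then $c\eta\in H(\mathbb C)$. After changing $\eta$ by a point of $H(\bar{\mathbb Q})$, we have $c\eta\in H^\circ(\mathbb C)$. Every $H^\circ$-stable rational subspace of a tensor construction then underlies a subobject, so it is $H$-stable. Chevalley's theorem gives $H=H^\circ$. ∎

**3.4. Theorem** (Wüstholz). *For an abelian variety $A$ over $\bar{\mathbb Q}$, the group $G_{dRB}(A)$ is reductive and has the same commutant in $\mathrm{End}(H^1_B(A))$ as $G_B(A)$.*

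*Proof.* This is a consequence of the analytic subgroup theorem [Wü]. See [An04, §7.5.3] and [HW]. ∎

**3.5.** An *Ogus structure* over a number field $K$ is a finite-dimensional $K$-vector space $D$ with a bijective Frobenius-semilinear operator $\varphi_v$ on $D\otimes K_v$ for almost all $v$. Passing to the limit over $K\subset\bar{\mathbb Q}$ gives a Tannakian category $\mathrm{Og}$ over $\mathbb Q$, with fibre functor $D\mapsto D\otimes_K\bar{\mathbb Q}$. See [An04, §7.1].

Hodge classes on abelian varieties are compatible with crystalline Frobenius [Og, Bl]. This gives a tensor functor $\mathcal A\to\mathrm{Og}$, and hence a subgroup $G_{Og}(M)\subset G_{dR}(M)$. An *Ogus class* of $M$ is a morphism $\mathbf 1\to M$ in $\mathrm{Og}$.

Let $f_v$ be the residue degree of $v$, and put $\Phi_v=\varphi_v^{f_v}$. This operator is linear. If $K$ is large enough, then $\Phi_v$ is a point of $G_{dR}(M)$ for almost all $v$.

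**3.6. Lemma.** *Let $M,N\in\mathcal A$.*

1. *We have $\mathrm{Hom}_{Og}(M,N)\otimes_{\mathbb Q}\bar{\mathbb Q}=\mathrm{Hom}_{G_{Og}(M\oplus N)}(H_{dR}(M),H_{dR}(N))$.*
2. *Every element of $\mathrm{Hom}_{Og}(M,N)$ preserves the Hodge filtration.*

*Proof.* The first claim is extension of scalars for a Tannakian category with a fibre functor over $\bar{\mathbb Q}$. See [DMOS, II, §3].

The second is due to Ogus. It suffices to take an abelian variety $X/K$ and a class $x\in H^j_{dR}(X/K)$ with $\varphi_vx=p^nx$ for almost all $v$, and to prove $x\in\mathrm{Fil}^n$. For almost all $v$, the class $x$ lies in the crystalline lattice $\Lambda_v$. By Mazur's theorem [BO, 8.26], the image of $\Lambda_v\cap\varphi_v^{-1}(p^n\Lambda_v)$ in $\Lambda_v/p$ is $\mathrm{Fil}^n$. So the image of $x$ in $H^j_{dR}/\mathrm{Fil}^n$ vanishes modulo almost all $v$, and is zero. ∎

**3.7. Conjecture.** *For $M\in\mathcal A$ we have*
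$$\mathrm{Og}(M):\ G_{Og}(M)=G_{dR}(M),\qquad\qquad\mathrm{dRB}(M):\ G_{dRB}(M)=G_B(M).$$

**3.8. Remark.** For $N\in\langle M\rangle$, each of the four groups of $N$ is the image of the corresponding group of $M$. So both statements pass from $M$ to $N$.

Assume $\mathrm{Og}(M)$. By Lemma 3.6(1), the functor $\langle M\rangle\to\mathrm{Og}$ is fully faithful. As $G_{Og}(M)$ is reductive, subobjects in $\mathrm{Og}$ of objects of $\langle M\rangle$ are images of idempotents. Hence simple objects of $\langle M\rangle$ stay simple in $\mathrm{Og}$.

## 4. Motives of CM type

*Readme. This section deals with the abelianisation. A motive in $\mathcal A$ is of CM type if its Mumford–Tate group is a torus. Such motives are generated by abelian varieties of CM type.*

**4.1. Proposition** (Ogus). *If $M$ is of CM type, then $\mathrm{Og}(M)$ holds.*

*Proof.* Otherwise a non-trivial character of the torus $G_{dR}(M)$ is trivial on $G_{Og}(M)$. It occurs in some $N\in\langle M\rangle$. By Lemma 3.6(1), $N$ has an Ogus class that is not a Hodge class. This contradicts Ogus's theorem for abelian varieties of CM type [Og, 4.16]. ∎

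The next argument rests on the linear independence of CM periods, as in [WW]. Periods of CM motives are also studied in [KO], and we claim no priority for this step.

**4.2. Proposition.** *Let $M$ be of CM type. If $G_B(M)$ splits over an abelian extension of $\mathbb Q$, then $\mathrm{dRB}(M)$ holds.*

*Proof.* Choose an imaginary cyclotomic field $F$ that splits $G_B(M)$. Put $\Gamma=\mathrm{Gal}(F/\mathbb Q)$, and let $\iota\in\Gamma$ be complex conjugation. Let $A$ be a product of abelian varieties, one for each CM type of $F$. Then $G_B(A)$ is the Serre group of $F$, and $M\in\langle H^1(A)\rangle$ by its universal property [DMOS, III]. The character group is
$$X=\{n\colon\Gamma\to\mathbb Z\ :\ n+\iota n\text{ is constant}\}.$$
The weights of $H^1(A)$ are the indicator functions $1_\Psi$ of the CM types $\Psi\subset\Gamma$.

Let $X_0\subset X$ consist of the characters trivial on $G_{dRB}(A)$. It is a $\Gamma$-submodule, and it is saturated by Lemma 3.3. We show that $X_0=0$.

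By Theorem 3.4, $X_0$ contains no difference $1_\Psi-1_{\Psi'}$ with $\Psi\ne\Psi'$. It contains no non-zero constant, because $2\pi i$ is transcendental. So $\iota$ acts on $X_0$ by $-1$.

Suppose $X_0\ne0$. Then $X_0\otimes\mathbb Q$ contains the minimal ideal of $\mathbb Q[\Gamma]$ attached to some character $\chi$. Let $d$ be the order of $\chi$, let $\gamma\in\Gamma$ generate $\Gamma/\ker\chi$, and put
$$f=\Big(\sum_{\kappa\in\ker\chi}\kappa\Big)\prod_{q\mid d,\ q\text{ prime}}(1-\gamma^{d/q}).$$
A character that does not vanish on $f$ is a faithful character of $\Gamma/\ker\chi$, hence a Galois conjugate of $\chi$. Thus $f$ lies in the minimal ideal, and by saturation $f\in X_0$.

The sums $\sum_{q\in Q}d/q$, for $Q$ a set of prime divisors of $d$, are distinct modulo $d$. So $f$ is non-zero and takes values in $\{0,\pm1\}$. As $\iota f=-f$, there is a CM type $\Psi$ containing the set where $f=1$. Then $1_\Psi-f$ is the indicator function of a different CM type, a contradiction. ∎

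## 5. Deligne's construction

*Readme. Following [De, 2.3.10], we attach an abelian variety to an adjoint motive. A motivic account is given in [Co]. We always use $\mathbb Q(i)$ as the auxiliary field, and we keep track of the determinant.*

**5.1.** Let $L$ be an adjoint motive. Put $G=G_B(L)$, and let $h\colon\mathbb S\to G_{\mathbb R}$ define the Hodge structure, with Hodge cocharacter $\mu$. The Hodge types of $\mathrm{Lie}\,G$ are $(-1,1)$, $(0,0)$ and $(1,-1)$, and conjugation by $h(i)$ is a Cartan involution.

By [De, 1.2 and 2.3.4], the group $G_{\mathbb R}$ is a product of absolutely simple groups $G_\tau$, and $h_\tau$ is trivial exactly when $G_\tau$ is compact. Complex conjugation acts on the Dynkin diagram $\Delta$ by the opposition involution, which commutes with $\Gamma_{\mathbb Q}$.

The real group $G_\tau$ determines $h_\tau$ up to conjugation and inversion. Indeed, all Cartan involutions are conjugate. In the non-compact case, $h_\tau$ factors through the connected centre of the maximal compact subgroup, which is a circle. The Hodge types then leave two mutually inverse choices.

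Let $\tilde G$ be the simply connected cover of $G$, and $\tilde\mu$ the fractional cocharacter lifting $\mu$. For a node $s\in\Delta$, let $V(s)$ be the corresponding fundamental representation. We call $s$ *compact* or *non-compact* according to its factor $G_\tau$.

**5.2. Definition.** A subset $S\subset\Delta$ is *admissible* if it is $\Gamma_{\mathbb Q}$-stable, meets every connected component, and has the following property: for each non-compact $s\in S$, the cocharacter $\tilde\mu$ has exactly two weights $r(s)$ and $r(s)-1$ on $V(s)$.

An admissible set is *balanced* if $r(s)=\frac12$ for all its non-compact nodes. The group $G$ is *balanced* if it has a balanced admissible set.

**5.3. Lemma.** *An admissible set exists. If $G$ is $\mathbb Q$-simple, it is balanced in each of the following cases:*

1. *$G$ is not of type $A_n$ with $n\ge2$;*
2. *$G$ is a factor of $G_B(A)^{ad}$ for an abelian variety $A$ without factors of type IV.*

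*Proof.* Choose an abelian variety $A$ such that $G$ is a factor of $G_B(A)^{ad}$. Let $S$ consist of the highest weights of the non-trivial irreducible representations of the simple factors of $\tilde G_{\mathbb C}$ that occur in $H^1_B(A)_{\mathbb C}$. This is an admissible set of nodes by [De, 1.3 and 2.3.7]. Case 1 is read off from [De, table 1.3.9].

In case 2, the connected centre of $G_B(A)$ consists of the homotheties. So the semisimple part of the Hodge cocharacter has weights $\pm\frac12$ on $H^1$. A non-compact $V(s)$ with $s\in S$ is a tensor factor of an irreducible constituent for the derived group. It already has two weights differing by $1$. Hence each other tensor factor has a single weight, which is $0$ because the trace vanishes. Thus $r(s)=\frac12$. ∎

**5.4. Choices.** Fix an admissible set $S$ on which $\dim V(s)$ is constant. For all sufficiently divisible $n$, the representation $\bigoplus_{s\in S}V(s)^{\oplus n}$ descends to a representation $V_0$ of $\tilde G$ over $\mathbb Q$. Fix such an $n$.

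The centre of $\mathrm{End}_{\tilde G}(V_0)$ is the étale algebra $F_S$ with $\mathrm{Hom}(F_S,\bar{\mathbb Q})=S$. Put
$$W=F_S\otimes\mathbb Q(i),\qquad V=V_0\otimes\mathbb Q(i),\qquad Z=\mathrm{Res}_{W/\mathbb Q}\mathbb G_m .$$
By 5.1, $W$ is a product of CM fields. Its embeddings are the pairs $(s,\pm)$, and the eigenspace $V_{s,\pm}$ is $V(s)^{\oplus n}$. So $V$ is free over $W$, of rank $m=n\dim V(s)$.

Let $\mathbf G\subset\mathrm{GL}_W(V)$ be generated by $Z$ and the image of $\tilde G$. The centre of $\tilde G$ acts through $Z$, so $\mathbf G/Z=G$. The determinant $\det_W\colon\mathbf G\to Z$ is trivial on $\tilde G$ and is $z\mapsto z^m$ on $Z$.

Define a fractional cocharacter $a$ of $Z$ by
$$a(s,\pm)=1-r(s)\quad(s\text{ non-compact}),\qquad\quad a(s,+)=1,\quad a(s,-)=0\quad(s\text{ compact}).$$

**5.5. Proposition.** *There is an abelian variety $B$ over $\bar{\mathbb Q}$ with $H^1_B(B)=V$ and Hodge cocharacter $\mu'=a\cdot\tilde\mu$. The group $G_B(B)$ lies in $\mathbf G$ and contains the image of $\tilde G$. The adjoint motive of $G_B(B)^{ad}=G$ is $L$, and $\det_W\circ\mu'=ma$.*

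*Proof.* The weights of $\mu'$ on $V_{\mathbb C}$ are $0$ and $1$. The complex conjugate of $(s,\pm)$ is $(\bar s,\mp)$, and $V(\bar s)$ is dual to $V(s)$. So $r(\bar s)=1-r(s)$ for non-compact $s$, and therefore $a+\bar a=1$. Since $h$ has weight $0$, the cocharacter $\mu'$ defines a Hodge structure $h'$ of type $\{(1,0),(0,1)\}$.

This structure factors through the subgroup generated by $\tilde G$ and $\{z\in Z: z\bar z\in\mathbb G_m\}$. On the quotient of that subgroup by the homotheties, $h'(i)$ induces a Cartan involution. So $V$ is polarisable [De, 1.1.18], and is the $H^1$ of a complex abelian variety $B$. Its Mumford–Tate group surjects onto $G$, because $G$ is the Mumford–Tate group of $h$. The assertions about $G_B(B)$, $L$ and $\det_W$ follow.

It remains to descend $B$. For $\sigma\in\mathrm{Aut}(\mathbb C/\bar{\mathbb Q})$, the adjoint motive of $\sigma B$ is $\sigma(L_{\mathbb C})=L_{\mathbb C}$. Only countably many polarisable rational Hodge structures of weight one have adjoint datum $(G,h)$. Indeed, there are countably many choices for the group and its representation, and a lift of $h$ is determined by its image in the abelianisation. So the moduli point of $B$, with any polarisation, has a countable orbit under $\mathrm{Aut}(\mathbb C/\bar{\mathbb Q})$. It is therefore algebraic. ∎

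## 6. The main propositions

*Readme. We exclude graphs between simple factors, first for periods and then for Frobenius operators.*

**6.1. Proposition.** *Let $L$ be an adjoint motive, and put $G=G_B(L)$ and $H=G_{dRB}(L)$. Assume that $H_{\bar{\mathbb Q}}$ surjects onto every simple factor $G_\tau$, and let $\pi$ be as in Lemma 2.2. If $\pi(\tau)=\pi(\tau')$ with $\tau\neq\tau'$, then the $\mathbb Q$-simple factor of $G$ containing $G_\tau$ is not balanced.*

*Proof.* Suppose it is balanced. Replace $G$ by the product of the one or two $\mathbb Q$-simple factors containing $G_\tau$ and $G_{\tau'}$, and replace $L$ and $H$ accordingly. Then $H$ is $\mathbb Q$-simple.

Let $S_1$ be one Galois orbit in a balanced admissible set for the factor containing $G_\tau$. Put
$$S_0=\pi(S_1),\qquad S=\pi^{-1}(S_0).$$
The set $S$ is Galois stable and meets every component. The dimension of $V(s)$ is constant on $S$.

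Given $s\in S$, choose $s_1\in S_1$ with $\pi(s_1)=\pi(s)$. The real factors containing $s$ and $s_1$ are both isomorphic over $\mathbb R$ to the same factor of $H_{\mathbb R}$. The resulting isomorphism between them carries $s$ to $s_1$. So $s$ is compact if and only if $s_1$ is. In the non-compact case, 5.1 shows that the weights on $V(s)$ agree up to sign with those on $V(s_1)$, which are $\pm\frac12$. Hence $S$ is admissible and balanced, and $a(s,\pm)$ depends only on $(\pi(s),\pm)$.

Let $B$ be given by Proposition 5.5. Put $W_0=F_{S_0}\otimes\mathbb Q(i)\subset W$, and let $Z_0\subset Z$ be its torus of units. We have just seen that $ma$ is a cocharacter of $Z_0$. As $Z_0$ is defined over $\mathbb Q$, it follows that $\det_W(G_B(B))\subset Z_0$. The image of $G_{dRB}(B)$ in $G$ is $G_{dRB}(L)=H$. Therefore
$$G_{dRB}(B)\subset\{g\in\mathbf G:\ g\bmod Z\in H,\ \ {\det}_W(g)\in Z_0\}.$$

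Let $\tilde H$ be the identity component of the preimage of $H$ in $\tilde G$. A geometric point of the right-hand side is a product $zx$, with $x\in\tilde H$, $z\in Z$ and $z^m\in Z_0$. So its identity component is the group $\mathbf H$ generated by $Z_0$ and the image of $\tilde H$. By Lemma 3.3, $G_{dRB}(B)\subset\mathbf H$.

Choose $s,s'\in S$ in the components $\tau,\tau'$ with $\pi(s)=\pi(s')$. The spaces $V_{s,+}$ and $V_{s',+}$ are isomorphic representations of $\tilde H$, and $Z_0$ acts on them by the same character. So they are isomorphic under $G_{dRB}(B)_{\bar{\mathbb Q}}$. By Theorem 3.4 they are isomorphic under $G_B(B)_{\bar{\mathbb Q}}$. But $\tilde G_\tau$ acts non-trivially on the first and trivially on the second, a contradiction. ∎

**6.2. Proposition.** *Let $L_1$ and $L_2$ be simple adjoint motives satisfying $\mathrm{Og}(L_1)$ and $\mathrm{Og}(L_2)$. If $\mathrm{Hom}_{Og}(L_1,L_2)\ne0$, then $L_1\cong L_2$ as motives.*

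The proof occupies the rest of this section. Write $G_i=G_B(L_i)$, and let $\Delta_i$ be its Dynkin diagram.

**6.3. An isomorphism of Lie algebras.** Let $f\colon L_1\to L_2$ be a non-zero morphism in $\mathrm{Og}$. By Remark 3.8 it is an isomorphism. Conjugation by $f$ carries $G_{Og}(L_1)=G_{dR}(L_1)$ onto $G_{Og}(L_2)=G_{dR}(L_2)$.

The Lie algebra of $G_{dR}(L_i)$ is the de Rham realisation of the submotive $\mathrm{ad}(L_i)\subset L_i\otimes L_i^\vee$. So conjugation by $f$ restricts to an isomorphism of Lie algebra objects
$$\psi\colon L_1\to L_2\quad\text{in }\mathrm{Og}.$$
It induces an isomorphism $G_{dR}(L_1)\to G_{dR}(L_2)$, and thus an isomorphism of diagrams $\delta\colon\Delta_1\to\Delta_2$.

**6.4. The marked diagrams agree.** We claim that $\delta$ is $\Gamma_{\mathbb Q}$-equivariant. Fix $k\geq0$ and put $R_i=\mathrm{End}_{\mathcal A}(L_i^{\otimes k})$. By Remark 3.8 this is also the endomorphism algebra in $\mathrm{Og}$. So $\psi$ induces an isomorphism of $\mathbb Q$-algebras $R_1\to R_2$.

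The primitive central idempotents of $R_i\otimes\bar{\mathbb Q}$ are the isotypic projectors $e_\lambda$, where $\lambda$ runs through the highest weights in $L_i^{\otimes k}$. The Betti realisation shows that $\gamma(e_\lambda)=e_{\gamma\lambda}$ for $\gamma\in\Gamma_{\mathbb Q}$. The de Rham realisation shows that $R_1\to R_2$ sends $e_\lambda$ to $e_{\delta\lambda}$. Hence $\delta\gamma\lambda=\gamma\delta\lambda$.

The representation $\mathrm{Lie}\,G_1$ is faithful and self-dual, so every dominant weight of $G_1$ occurs for some $k$. These weights span the rational weight space, and the claim follows.

By Lemma 3.6(2), both $\psi$ and its inverse preserve the Hodge filtration. The type of the parabolic subalgebra $\mathrm{Fil}^0H_{dR}(L_i)$ determines the conjugacy class of the minuscule cocharacter $\mu_i$. So $\delta$ carries the class of $\mu_1$ to that of $\mu_2$.

**6.5. Two abelian varieties.** Choose an admissible set $S_1\subset\Delta_1$ consisting of one Galois orbit. By 6.4 the set $S_2=\delta(S_1)$ is admissible, with the same compact nodes and the same function $r$.

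Apply Proposition 5.5 to $L_1$ and $L_2$ with the same integer $n$. Through $\delta$, the two constructions have the same $W$, $Z$, $m$ and $a$. We obtain abelian varieties $B_1,B_2$ and groups $\mathbf G_1,\mathbf G_2$.

Let $D_i$ be the motive attached to the representation $\det_W$ of $G_B(B_i)$ on $W$. Its Hodge cocharacter is $ma$ for both values of $i$. By 3.1, $D_1\cong D_2$ as motives with $W$-action.

Choose framings of $H^1(B_i)$, and use them to let $\mathbf G_{i,\bar{\mathbb Q}}$ act on $H^1_{dR}(B_i)$. Then $\psi$ gives an isomorphism $\theta\colon\tilde G_{1,\bar{\mathbb Q}}\to\tilde G_{2,\bar{\mathbb Q}}$ inducing $\delta$. Corresponding $W$-eigenspaces are $V(s)^{\oplus n}$ and $V(\delta s)^{\oplus n}$. So there is a $W$-linear, $\theta$-equivariant isomorphism
$$g\colon H^1_{dR}(B_1)\to H^1_{dR}(B_2).$$
Conjugation by $g$ carries $\mathbf G_1$ to $\mathbf G_2$ and induces $\psi$ on the Lie algebras of the adjoint groups.

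**6.6. Comparing Frobenius.** Let $K$ be a number field over which all these objects and morphisms are defined, and which is large enough in the sense of 3.5. For almost all $v$, let $\Phi_{i,v}\in\mathbf G_i(\bar K_v)$ be the linear Frobenius of $B_i$. Put
$$c_v=\Phi_{2,v}^{-1}\,g\,\Phi_{1,v}\,g^{-1}\in\mathbf G_2(\bar K_v).$$
Since $\psi$ commutes with Frobenius, $c_v$ has trivial image in $G_2$. So $c_v$ lies in the centre $Z$. Since $D_1\cong D_2$, we have $\det_W\Phi_{1,v}=\det_W\Phi_{2,v}$, and hence $c_v^m=\det_W(c_v)=1$. It follows that
$$\Phi_{2,v}^m=g\,\Phi_{1,v}^m\,g^{-1}.$$

Fix a prime $\ell$, and let $\rho_i$ be the Galois representation on the $\ell$-adic $H^1$ of $B_i$. The crystalline and $\ell$-adic Frobenius operators of an abelian variety over a finite field have the same characteristic polynomial. By Chebotarev's theorem,
$$\mathrm{tr}\,\rho_1(\sigma^m)=\mathrm{tr}\,\rho_2(\sigma^m)\qquad\text{for all }\sigma\in\mathrm{Gal}(\bar{\mathbb Q}/K).$$
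The image of $\rho_1\oplus\rho_2$ is a compact $\ell$-adic Lie group, so its set of $m$-th powers contains an open subgroup. Over a finite extension of $K$, the two representations therefore have the same character. By Faltings's semisimplicity and isogeny theorems [Fa], $B_1$ and $B_2$ are isogenous over $\bar{\mathbb Q}$. Their adjoint motives $L_1$ and $L_2$ are then isomorphic. This proves Proposition 6.2. ∎

## 7. The main theorem

**7.1. Theorem.** *Let $M_1,M_2\in\mathcal A$ satisfy the Ogus conjecture. Then so does $M=M_1\oplus M_2$. Consequently the motives that satisfy it form a Tannakian subcategory of $\mathcal A$.*

*Proof.* A faithful representation of $G_B(M)^{ab}$ is a motive of CM type. By Proposition 4.1, $G_{Og}(M)$ surjects onto $G_{dR}(M)^{ab}$.

Let $H$ be the image of $G_{Og}(M)$ in $G_{dR}(M)^{ad}=\prod_\tau G_\tau$. Each $\mathbb Q$-simple factor of $G_B(M)^{ad}$ is a factor of $G_B(M_1)^{ad}$ or of $G_B(M_2)^{ad}$. So its adjoint motive satisfies the Ogus conjecture. In particular $H^\circ$ surjects onto each $G_\tau$.

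Suppose $H$ is a proper subgroup. By Lemma 2.2, there are $\tau\ne\tau'$ such that $H^\circ$, and hence $H$, does not surject onto $G_\tau\times G_{\tau'}$. By Goursat's lemma the image of $H$ is the graph of an isomorphism. Its differential is an $H$-equivariant isomorphism $\mathrm{Lie}\,G_\tau\to\mathrm{Lie}\,G_{\tau'}$.

The indices $\tau$ and $\tau'$ belong to distinct $\mathbb Q$-simple factors, because $H$ surjects onto each of those. Let $L$ and $L'$ be the corresponding adjoint motives. Lemma 3.6(1) gives $\mathrm{Hom}_{Og}(L,L')\ne0$, so $L\cong L'$ by Proposition 6.2. This is impossible, as $L$ and $L'$ are representations of $G_B(M)$ with different kernels.

Lemma 2.1 now gives $\mathrm{Og}(M)$. The last assertion follows from Remark 3.8. ∎

**7.2. Theorem.** *Let $M_1,M_2\in\mathcal A$ satisfy the de Rham–Betti conjecture. Assume:*

1. *every $\mathbb Q$-simple factor of $G_B(M_1)^{ad}$ that is isomorphic to a factor of $G_B(M_2)^{ad}$ is balanced;*
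2. *every $\mathbb Q$-simple torus that is an isogeny factor of both $G_B(M_1)^{ab}$ and $G_B(M_2)^{ab}$ splits over an abelian extension of $\mathbb Q$.*

*Then $M=M_1\oplus M_2$ satisfies the de Rham–Betti conjecture.*

*Proof.* Let $X_i$ be the rational character space of $G_B(M_i)^{ab}$. That of $G_B(M)^{ab}$ is $X_1+X_2$. Suppose $G_{dRB}(M)$ does not surject onto $G_B(M)^{ab}$. Then it has trivial image in some $\mathbb Q$-simple quotient torus $T$, with rational character space $Y$.

By hypothesis $Y\cap X_1=Y\cap X_2=0$. So the simple Galois module $Y$ embeds in a quotient of $X_2$ and in a quotient of $X_1$. By condition 2, $T$ splits over an abelian field. Proposition 4.2, applied to a faithful representation of $T$, gives a contradiction.

The image $H$ of $G_{dRB}(M)$ in $G_B(M)^{ad}$ is connected and surjects onto both groups $G_B(M_i)^{ad}$. Suppose it is proper. By Lemma 2.2, $\pi(\tau)=\pi(\tau')$ for some $\tau\ne\tau'$. These two factors cannot come from the same $M_i$. So we may assume that they lie in $\mathbb Q$-simple factors $G'$ of $G_B(M_1)^{ad}$ and $G''$ of $G_B(M_2)^{ad}$, respectively.

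The $\mathbb Q$-simple factor of $H$ containing $H_{\pi(\tau)}$ maps isomorphically onto both $G'$ and $G''$. By condition 1, $G'$ is balanced. This contradicts Proposition 6.1, and Lemma 2.1 finishes the proof. ∎

**7.3. Theorem.** *Let $M\in\mathcal A$. Assume that all simple factors of $G_B(M)^{ad}_{\bar{\mathbb Q}}$ have type $A_1$, and that $G_B(M)^{ab}$ splits over an abelian extension of $\mathbb Q$. Then $\mathrm{dRB}(M)$ holds.*

*Proof.* Proposition 4.2 gives surjectivity onto the abelianisation. Let $L$ be the adjoint motive of $G_B(M)^{ad}$, which we may assume is non-zero. Apply Proposition 5.5 to $L$ with $S=\Delta$.

By Theorem 3.4, the groups $G_{dRB}(B)$ and $G_B(B)$ have the same invariant subspaces in $V_{\bar{\mathbb Q}}$. So the connected group $G_{dRB}(B)$ acts irreducibly on each two-dimensional constituent. Its image in $\mathrm{GL}_2$ therefore contains $\mathrm{SL}_2$. Thus $G_{dRB}(L)_{\bar{\mathbb Q}}$ surjects onto every simple factor.

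All $\mathbb Q$-simple factors are balanced by Lemma 5.3. So $\pi$ is injective by Proposition 6.1, and Lemmas 2.2 and 2.1 apply. ∎

**7.4. Remark.** The hypotheses of Theorem 7.3 are stable under direct sums. Hence the de Rham–Betti conjecture holds for every finite product of abelian varieties from the following list.

1. Abelian varieties $A$ with multiplication by a totally real field of degree $\dim A$ and without a factor of CM type. Their Hodge groups are semisimple subgroups of a restriction of scalars of $\mathrm{SL}_2$.
2. Elliptic curves, and the fourfolds whose Hodge group is Mumford's form of $\mathrm{SL}_2^3$ up to isogeny.
3. The Jacobians $J_1(N)$. Their non-CM factors are of $\mathrm{GL}_2$-type, with geometric endomorphism algebras that have totally real centre [Ri]. Their CM factors are isogenous to powers of elliptic curves [Sh].
4. Abelian varieties with complex multiplication by abelian number fields, such as the Jacobians of Fermat curves.

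**7.5. Theorem.** *Let $A_1,\dots,A_k$ be abelian varieties over $\bar{\mathbb Q}$, with product $A$.*

1. *If $\mathrm{Og}(A_i)$ holds for every $i$, then $\mathrm{Og}(A)$ holds.*
2. *If $\mathrm{dRB}(A_i)$ holds for every $i$, and at most one $A_i$ has a simple factor of type IV, then $\mathrm{dRB}(A)$ holds.*

*Proof.* By induction we may take $k=2$. The first claim is Theorem 7.1 for $M_i=H^1(A_i)$. For the second, assume that $A_1$ has no factor of type IV. Then condition 1 of Theorem 7.2 holds by Lemma 5.3. Condition 2 holds because $G_B(A_1)^{ab}$ is a split torus of rank at most one. ∎
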